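\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\id}{{\rm id}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Z}{\mathbb{Z}}

\title{The Spectrum on 1-Forms Determines the\\ Compact Symmetric Spaces of Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed Riemannian manifold whose Laplacian on 1-forms has the same spectrum as that of a compact rank one symmetric space is isometric to that space. There is no restriction on the dimension. For the sphere $S^n$ this was known for $n=2,3$ and $16\le n\le 93$. Constant positive curvature is likewise determined by the spectrum on 1-forms. Using pseudodifferential projections, we recover the heat trace on functions from the spectrum on 1-forms, and we then isolate the Ricci curvature by subtracting one heat trace from the other. We also show that, among K\"ahler manifolds, $\CP^m$ is determined by its spectrum on functions for every $m$, and by its spectrum on $p$-forms outside a sparse set of pairs $(m,p)$.
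\end{abstract}

\tableofcontents

\section{Introduction}

Whether spheres and projective spaces can be recognized from the eigenvalues of a Laplacian is a classical question of spectral geometry \cite{BGM}. The known answers come from the first coefficients of the heat trace, and they depend on the dimension. Tanno showed that $S^n$ is determined by its spectrum on functions for $n\le6$, and by its spectrum on 1-forms for $n=2,3$ and $16\le n\le93$ \cite{Tanno1,Tanno2}. Among K\"ahler manifolds, he characterized $\CP^m$ by functions for $m\le6$ and by 1-forms for $8\le m\le51$. Building on work of Chen--Vanhecke and Goldberg, Li \cite{Li} did the same for $p$-forms with $p$ even and positive, with at most two exceptional dimensions for each $p$. The other results known to us that hold in all dimensions use several spectra at once \cite{Patodi,Donnelly}, or assume that the metric is nearly round \cite{Tanno3} or cohomologically Einstein \cite{CV}.

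In this paper we settle the problem for 1-forms. \emph{Every compact rank one symmetric space is determined, among all closed connected Riemannian manifolds, by its spectrum on 1-forms} (Theorem \ref{main}). We also settle the K\"ahler problem for functions in every dimension, and for $p$-forms unless $(m,p)$ is one of the solutions $(48,20),(48,76),(675,285),\dots$ of a Pell equation (Theorem \ref{kahler}). We do not decide whether $S^n$ is determined by its spectrum on functions for $n\geq7$.

Our starting point is the way the Ricci curvature is extracted from heat traces by Floricel, Ghorbanpour and Khalkhali \cite{FGK} and by Dong, Ghorbanpour and Khalkhali \cite{DGK}. Since
\[
\Delta_1=\nabla^*\nabla+\ric,
\]
the heat coefficients of $\Delta_1$ mix the Ricci tensor with terms that are already present for $\Delta_0$, and a subtraction removes those terms. In \cite{FGK,DGK} the subtraction is made in the localized coefficient $a_2$. Localized coefficients are not determined by eigenvalues, but the same step at the next order gives an identity that goes back to Patodi \cite{Patodi}:
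\begin{equation}\label{subtract}
a_4(\Delta_1)-(n-15)\,a_4(\Delta_0)=\frac1{24}\int_M\big(10|\ric|^2+R^2\big).
\end{equation}
This identity detects Einstein metrics in every dimension. It requires two spectra, however, and we are given only one. The nonzero eigenvalues of $\Delta_0$ occur in the spectrum of $\Delta_1$, but they carry no label, and our main task is to locate them.

The eigenvalues of a rank one symmetric space fall into finitely many bands. By the method of Weinstein \cite{Weinstein} and Colin de Verdi\`ere \cite{CdV}, used for the isospectral problem on functions by Zelditch \cite{Zelditch}, the projections onto these bands are pseudodifferential on any isospectral manifold. The projection onto exact forms has a symbol of rank one, so it selects a single band. We show that it selects the correct band, with the correct multiplicities.

The paper is organized as follows. Section \ref{prelim} recalls the heat coefficients, the spectra of the model spaces, and facts about periodic geodesic flows. In Section \ref{recover} we recover the heat trace on functions. In Section \ref{rigid} we show that the metric is Einstein and locally symmetric, and we identify it. Section \ref{kahlersec} treats K\"ahler manifolds. Appendix \ref{app} contains the computation of $a_6$ that is used in Section \ref{rigid}.

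\section{Preliminaries}\label{prelim}

All manifolds are closed and connected, of dimension $n\ge2$. They need not be orientable. Spectra are counted with multiplicity.

\subsection{Heat coefficients}

Let $\Delta_p$ be the Hodge Laplacian on complex $p$-forms on $M$. We write $\theta_M(t)=\Tr e^{-t\Delta_0}$ and
\[
\Tr e^{-t\Delta_p}\sim(4\pi t)^{-n/2}\sum_{j\ge0}a_{2j}(\Delta_p)\,t^j,\qquad t\to0^+.
\]
Let $V$ be the volume, $R$ the scalar curvature and $\bar R$ its mean value. Patodi's formulas \cite{Patodi,Gilkey} are
\begin{equation}\label{patodi}
\begin{gathered}
a_0(\Delta_p)=\binom npV,\qquad
a_2(\Delta_p)=\Big(\frac16\binom np-\binom{n-2}{p-1}\Big)\bar RV,\\
a_4(\Delta_p)=\binom np\alpha+\binom{n-2}{p-1}\beta+\binom{n-4}{p-2}\gamma,
\end{gathered}
\end{equation}
where
\begin{gather*}
\alpha=\frac1{360}\int\big(2|\Rm|^2-2|\ric|^2+5R^2\big),\qquad
\beta=\frac1{12}\int\big(-|\Rm|^2+6|\ric|^2-2R^2\big),\\
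\gamma=\frac12\int\big(|\Rm|^2-4|\ric|^2+R^2\big).
\end{gather*}
They imply \eqref{subtract}. Any one spectrum determines $n$ and $V$, and the spectrum on 1-forms determines $\bar R$ unless $n=6$.

\subsection{The spectra of the model spaces}

By a \emph{model space} $X$ we mean a spherical space form of curvature $1$, or one of $\CP^m$, $\mathbb{HP}^m$ ($m\ge2$) and $\mathbb{OP}^2$ with sectional curvatures ranging over $[1,4]$. Every compact rank one symmetric space is homothetic to a model space. Put $d=1,2,4,8$ in the four cases. The Jacobi operator of a unit vector has, on the orthogonal complement of that vector, the eigenvalues $1$ and $4$ with multiplicities $n-d$ and $d-1$. Set
\[
\rho=\frac{n+d-2}2,\qquad \Sigma=\{l(l+2\rho):l=0,1,2,\dots\},
\]
and let $r=2$ if $X=\CP^m$ and $r=1$ otherwise.

\begin{lemma}\label{model}
Let $X$ be a model space of dimension $n\ge4$.
\begin{enumerate}
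\item[(i)] For each $p$, the spectrum of $\Delta_p$ lies in finitely many translates of $\Sigma$.
\item[(ii)] There is a finite set $C\subset(0,\infty)$ such that the spectrum of $\Delta_1$ consists of $r$ copies of the nonzero spectrum of $\Delta_0$, which lies in $\Sigma$, and of eigenvalues $l(l+2\rho)+c$ with $c\in C$.
\item[(iii)] For space forms, $C=\{n-2\}$. For $\CP^m$, the integer $l$ is even for the eigenvalues of the first kind and odd for those of the second kind.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to invariant forms preserves these statements, so we may assume that $X=G/K$ is simply connected, with $G$ the identity component of its isometry group. Write $\mathfrak g=\mathfrak k+\mathfrak p$, choose a unit vector $H\in\mathfrak p$, and let $Z\subset K$ be its stabilizer, which is connected. The operator $\Delta_p$ is the Casimir operator \cite{IT}. An irreducible $G$-module $W$ occurs in the $p$-forms with multiplicity $\dim\Hom_K(W,\Lambda^p\mathfrak p_{\mathbb C})$.

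Consider the Iwasawa decomposition $\mathfrak g_{\mathbb C}=\mathfrak k_{\mathbb C}+\mathbb CH+\mathfrak n$. The space $\sigma=W^{\mathfrak n}$ is an irreducible $Z$-module. On it $H$ acts by $il$, where $l\geq 0$ is an integer because $\exp(2\pi H)=1$. The Casimir operator acts on $W$ by $l(l+2\rho)+c_\sigma$, where $c_\sigma$ is the Casimir eigenvalue of $\sigma$. It is positive unless $\sigma$ is trivial. Since $\sigma$ generates $W$ under $\mathfrak k$, the restriction map
\[
\Hom_K(W,\Lambda^p\mathfrak p_{\mathbb C})\to\Hom_Z(\sigma,\Lambda^p\mathfrak p_{\mathbb C})
\]
is injective. So only finitely many $\sigma$ occur, and (i) follows.

By the Cartan--Helgason theorem \cite[Ch.~V, Theorem 4.1]{Helgason}, $\sigma$ is trivial exactly when $W$ occurs in the functions, and it then occurs once. In that case its multiplicity in the 1-forms is at most $\dim\mathfrak p^Z=r$. For nontrivial $W$ this bound is attained by the forms $df$ and, on $\CP^m$, $Jdf$. Trivial $W$ does not occur in the 1-forms. This proves (ii).

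On the sphere, the only nontrivial $\sigma$ in $\mathfrak p$ is the vector representation of $SO(n-1)$, for which $c_\sigma=n-2$. On $\CP^m$, the element $\exp(\pi H)\in Z$ acts on $\sigma$ by $(-1)^l$. It acts by $1$ on $\mathfrak p^Z$ and by $-1$ on the orthogonal complement. This proves (iii).
\end{proof}

\subsection{Pseudodifferential operators and periodic geodesic flows}\label{psido}

All pseudodifferential operators are classical. We regard principal symbols as functions on the unit cotangent bundle $SM$, which is connected, and we let $\Phi_t$ be the geodesic flow. We use the following standard facts \cite{DG,JS}. In them, $A$ and $A'$ are selfadjoint pseudodifferential operators on forms of two given degrees, each equal to the square root of the Laplacian up to an operator of order $-1$.

\begin{enumerate}
\item[(F1)] If $T$ is pseudodifferential of order $0$, so is $e^{itA}Te^{-itA'}$, and it depends smoothly on $t$. Its principal symbol at $v$ is the symbol of $T$ at $\Phi_tv$, carried back by parallel transport (Egorov's theorem).

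\item[(F2)] If $\Phi_t=\id$, then $e^{itA}$ is pseudodifferential of order $0$. On functions its principal symbol is $e^{i\pi\nu/2}$. Here $\nu$ is the number of conjugate points in $(0,t]$, counted with multiplicity, which is the same on all geodesics.

\item[(F3)] If $e^{itA}$ is the sum of a pseudodifferential operator of order $0$ and a compact operator, then $\Phi_t=\id$. This is (F1) applied to operators with scalar symbols.

\item[(F4)] The principal symbol of a pseudodifferential projection $\Pi$ of order $0$ is a projection of constant rank $k$, which we call the \emph{symbol rank}. We have $\Tr(\Pi e^{-t\Delta})\sim kV(4\pi t)^{-n/2}$. If $k=0$, then $\Pi$ is compact and hence has finite rank.
\end{enumerate}

We also need the Bott--Samelson theorem in the following form. See \cite[Chapter 7]{Besse} for B\'erard-Bergery's rational version and \cite{FLS} for the integral one.

\begin{theorem}\label{BS}
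If $\Phi_t=\id$ for some $t>0$, then $\pi_1(M)$ is finite, and the universal cover $\tilde M$ has the integral cohomology ring of a compact rank one symmetric space.
\end{theorem}

\section{The heat trace on functions}\label{recover}

Throughout this section $X$ is a model space of dimension $n\ge4$, and $M$ has the same spectrum on 1-forms as $X$. All operators act on $M$ unless stated otherwise, and all asymptotics are as $t\to0^+$.

\subsection{Spectral bands}

Choose $\Lambda$ so large that the sets $\Sigma+c$, for $c\in C\cup\{0\}$, are disjoint above $\Lambda$. Let $\Pi_c$ be the spectral projection of $\Delta_1$ for $(\Sigma+c)\cap(\Lambda,\infty)$, and write $\Pi=\Pi_0$. By Lemma \ref{model},
\begin{equation}\label{band}
\Tr(\Pi e^{-t\Delta_1})=r\,\theta_X(t)+(\text{an integer})+o(1).
\end{equation}
Put $B=\sqrt{\Delta_1+\rho^2}$, and let $P=d\Delta_0^{-1}d^*$ be the projection onto exact forms.

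\begin{lemma}\label{bands}
We have $\Phi_{2\pi}=\id$. The projections $\Pi_c$ are pseudodifferential of order $0$, and $\Pi$ has symbol rank $r$. There is exactly one $c\in C\cup\{0\}$ for which $P-P\Pi_c$ has finite rank.
\end{lemma}

\begin{proof}
The eigenvalues of $B$ are $l+\rho+O(1/l)$, so $U=e^{2\pi i(B-\rho)}$ differs from the identity by a compact operator. By (F3) and (F2), $\Phi_{2\pi}=\id$ and $U-I$ is pseudodifferential of order $-1$.

Changing $\Lambda$ changes the projections only by finite rank, so we may assume that $\|U-I\|<1/2$ above $\Lambda$. Let $Y=\frac1{2\pi i}\log U$ there, and $Y=0$ on the remaining finite dimensional space. The power series of the logarithm shows that $Y$ is pseudodifferential of order $-1$. For $\Lambda$ large, $B-Y$ has the eigenvalues $l+\rho$ on the range of $\Pi_c$. Therefore the order zero operator
\[
B^2-(B-Y)^2=2BY-Y^2
\]
acts there as the scalar $c$. Up to finite rank, each $\Pi_c$ is a polynomial in this operator, and so it is pseudodifferential. The symbol rank of $\Pi$ is $r$ by \eqref{band} and (F4).

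Finally, $P$ has symbol rank one and commutes with $\Delta_1$. So the $P\Pi_c$ are pseudodifferential projections whose symbol ranks add up to one.
\end{proof}

From now on $c$ denotes the number given by Lemma \ref{bands}. All but finitely many eigenvalues of $\Delta_0$ lie in $\Sigma+c$. We can therefore define
\[
B_0=\sqrt{\Delta_0+\rho^2-c},
\]
modified on a finite sum of eigenspaces so that its spectrum lies in $\rho+\{0,1,2,\dots\}$. Then
\begin{equation}\label{periodic}
e^{2\pi i(B_0-\rho)}=I,\qquad e^{2\pi i(B-\rho)}\Pi=\Pi.
\end{equation}

\subsection{A comparison of multiplicities}

By Theorem \ref{BS}, $N=|\pi_1(M)|$ is finite. Let $\tilde B$ and $\tilde B_0$ be given on $\tilde M$ by the same formulas as $B$ and $B_0$, the latter up to finite rank. Since $n\ge4$, the manifold $S\tilde M$ is simply connected. By the Gysin sequence,
\begin{equation}\label{gysin}
H^2(S\tilde M;\Z)\cong H^2(\tilde M;\Z),
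\end{equation}
and this group is torsion free. We write $\nabla$ for the covariant derivative along the geodesic flow.

\begin{lemma}\label{compare}
Let $\Pi'\le\Pi$ be a pseudodifferential orthogonal projection that commutes with $\Delta_1$. Suppose that the range of its principal symbol, pulled back to $S\tilde M$, has an orthonormal frame $e_1,\dots,e_k$ with $\nabla e_j=iw_je_j$ for real functions $w_j$. Then the mean $\mu_j$ of $w_j$ along an orbit does not depend on the orbit. It does not change when $e_j$ is multiplied by a function of modulus one. Moreover,
\begin{equation}\label{compeq}
N\Tr(\Pi'e^{-tB^2})=\sum_{j=1}^k\Tr e^{-t(\tilde B_0+\mu_j)^2}+O(1).
\end{equation}
If $N=1$, the error term converges to an integer.
\end{lemma}

\begin{proof}
We write $\equiv$ for equality modulo smoothing operators. Modulo such operators, lifting of complete symbols identifies the pseudodifferential operators on $M$ with the deck invariant ones on $\tilde M$. The inverse map is restriction to invariant sections. Let $\tilde\Pi'$ be a selfadjoint lift of $\Pi'$ whose kernel is supported near the diagonal; if $N=1$, take $\tilde\Pi'=\Pi'$. The heat kernel is uniformly smooth off the diagonal, so the left side of \eqref{compeq} equals $\Tr(\tilde\Pi'e^{-t\tilde B^2})+O(1)$.

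On $S\tilde M$ the map $\Phi_{2\pi}$ covers the identity, so it is a deck transformation. Hence $\Phi_L=\id$ there for $L=2\pi N$. By (F2), $e^{iL\tilde B}$ and $e^{iL\tilde B_0}$ are deck invariant pseudodifferential operators. Restricting to invariant sections and using \eqref{periodic}, we obtain
\[
e^{iL\tilde B}\tilde\Pi'\equiv e^{iL\rho}\tilde\Pi',\qquad e^{iL\tilde B_0}\equiv e^{iL\rho}.
\]
For the rest of the proof we work on $\tilde M$ and omit the tildes.

Choose an operator $S_j$ from functions to 1-forms with principal symbol $e_j$, and replace it by $\Pi'S_j$. Then $e^{iLB}S_je^{-iLB_0}\equiv S_j$. By (F1), this implies $\int_0^Lw_j\circ\Phi_s\,ds\in2\pi\Z$. By continuity the integral is a constant $L\mu_j$. A function of modulus one on $S\tilde M$ has the form $e^{if}$ with $f$ single valued. Multiplying $e_j$ by it adds to $w_j$ the derivative of $f$ along the flow, so $\mu_j$ is unchanged. The choice
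\[
f=-\frac1L\int_0^Ls\,(w_j-\mu_j)\circ\Phi_s\,ds
\]
makes $w_j$ equal to $\mu_j$. We assume that this has been done before choosing $S_j$.

Now set
\[
T_j=\frac1L\int_0^Le^{-i\mu_js}e^{isB}S_je^{-isB_0}\,ds.
\]
By (F1), the integrand has principal symbol $e_j$ for every $s$. Its values at $s=0$ and $s=L$ agree modulo smoothing operators. Integrating its derivative in $s$ therefore gives $BT_j\equiv T_j(B_0+\mu_j)$. With $T=(T_1,\dots,T_k)$ and $B'=\bigoplus_j(B_0+\mu_j)$, we have
\[
BT\equiv TB',\qquad \Pi'T\equiv T.
\]
The operator $T^*T$ has principal symbol $I$ and commutes with $B'$ modulo smoothing operators. After multiplying $T$ on the right by an asymptotic inverse square root of $T^*T$, we may assume that $T^*T\equiv I$. Then $\Pi'-TT^*$ has order $-1$ and is idempotent modulo smoothing operators, so it is smoothing.

Since $B^2T-TB'^2$ is smoothing, Duhamel's formula shows that $e^{-tB^2}T-Te^{-tB'^2}$ has trace norm $O(t)$. Consequently
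\[
\Tr(\Pi'e^{-tB^2})=\Tr e^{-tB'^2}+\Tr(\Pi'-TT^*)-\Tr(I-T^*T)+o(1).
\]
This proves \eqref{compeq}. If $N=1$, then $T$ is a Fredholm operator into the range of $\Pi'$, and the constant term above is minus its index.
\end{proof}

Heat coefficients are local, so $\Tr e^{-t\tilde B_0^2}=Ne^{(c-\rho^2)t}\theta_M(t)+O(1)$. Thus, if all $\mu_j$ vanish, \eqref{compeq} becomes
\begin{equation}\label{compzero}
\Tr(\Pi'e^{-t\Delta_1})=k\,e^{ct}\theta_M(t)+O(1).
\end{equation}

\begin{corollary}\label{rankone}
Let $\Pi'\le\Pi$ be a pseudodifferential orthogonal projection of symbol rank one that commutes with $\Delta_1$ and with complex conjugation. Suppose that $\Tr(\Pi'e^{-t\Delta_1})=at^{-n/2}+O(t^{1-n/2})$ for some constant $a$. Then \eqref{compzero} holds with $k=1$. If $N=1$, the error term converges to an integer.
\end{corollary}

\begin{proof}
Let $\ell$ be the range of the symbol, a line bundle over $S\tilde M$. It is parallel along the flow by (F1). Since $\Pi'$ commutes with conjugation, $\ell_{-v}=\overline{\ell_v}$. The map $v\mapsto-v$ acts trivially on the group \eqref{gysin}, so $c_1(\ell)=-c_1(\ell)$. The group is torsion free, so $\ell$ is trivial, and Lemma \ref{compare} applies to any unit section. By Weyl's law,
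\[
\Tr e^{-t(\tilde B_0+\mu)^2}-\Tr e^{-t\tilde B_0^2}
=-\int_0^\mu2t\Tr\big((\tilde B_0+s)e^{-t(\tilde B_0+s)^2}\big)\,ds
=-(b\mu+o(1))\,t^{(1-n)/2}
\]
for some $b>0$. No other term of this order occurs in \eqref{compeq}. Hence $\mu=0$.
\end{proof}

\subsection{The band of the exact forms}

\begin{proposition}\label{czero}
We have $c=0$.
\end{proposition}

\begin{proof}
Suppose that $c>0$. We first observe that the relation
\begin{equation}\label{wrong}
\theta_M(t)=e^{-ct}\theta_X(t)+O(1)
\end{equation}
cannot hold if $n\neq6$, or if $X$ is a space form. Indeed, it gives $\bar R_M=R_X-6c$. For $n\ne6$ this contradicts the equality of the coefficients $a_2(\Delta_1)$. If $X$ is a space form of dimension $6$, then $c=4$ and $\bar R_M=6$, and
\[
e^{-4t}(1+5t+12t^2+\cdots)=1+t+0\cdot t^2+\cdots
\]
shows that $\alpha=0$ on $M$. But in dimension $6$ we have $360\alpha=\int(2|{\rm W}|^2+\frac{24}5R^2)$, where ${\rm W}$ is the Weyl tensor. This is positive, which is a contradiction.

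If $r=1$, then Corollary \ref{rankone} with $\Pi'=\Pi$, together with \eqref{band}, gives \eqref{wrong}. Either $n\neq 6$ or $X$ is a space form, so this case is impossible. It remains to treat $X=\CP^m$, where $n=2m$ and $\rho=m$.

\smallskip
\emph{Step 1: the symbol of $\Pi$ is real.} By Lemma \ref{model}(iii), modulo compact operators,
\begin{equation}\label{halfperiod}
e^{i\pi B}=(-1)^m(2\Pi-I),\qquad e^{i\pi B_0}=(-1)^{m+1}.
\end{equation}
By (F3), $\Phi_\pi=\id$. By (F1), the holonomy around the geodesic of length $\pi$ through $v$ is $I-2\sigma(\Pi)(v)$, where $\sigma(\Pi)$ is the principal symbol. Holonomy is real, so the range of $\sigma(\Pi)$ is the complexification of a real plane bundle $\mathcal E$. Since $\Pi$ commutes with conjugation, $\mathcal E_{-v}=\mathcal E_v$. Since $P\Pi$ has finite rank, $\mathcal E_v\perp v$.

\smallskip
\emph{Step 2: $m$ is even, and $\mathcal E$ is orientable over each projectivized fibre.} Over such a fibre $\RP^{n-1}$, the trivial bundle of rank $n$ is the sum of the tautological line, of $\mathcal E$, and of a bundle of rank $n-3$. Let $a$ generate $H^1(\RP^{n-1};\Z_2)$. The class $((1+a)w(\mathcal E))^{-1}$ must vanish in degrees $n-2$ and $n-1$.

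The value $w(\mathcal E)=1+a+a^2$ is excluded by Wu's formula ${\rm Sq}^1w_2=w_1w_2$ for plane bundles, since $a^3\ne0$. If $w(\mathcal E)=1$ or $1+a$, the class is $\sum a^j$ or $\sum a^{2j}$, and it contains $a^{n-2}$. So $w(\mathcal E)=1+a^2$, and the class is $(1+a)\sum a^{4j}$. Hence $w_1(\mathcal E)=0$ and $4\mid n$.

\smallskip
\emph{Step 3: the case $H^2(\tilde M;\Z)=0$.} Orient $\mathcal E$ over the simply connected space $S\tilde M$. By Step 2, the orientations of $\mathcal E_v$ and $\mathcal E_{-v}$ agree. The orientation splits $\mathcal E\otimes\mathbb C$ as $\ell\oplus\bar\ell$, where $\ell$ is parallel along the flow and $\ell_{-v}=\ell_v$. By \eqref{gysin}, $\ell$ has a unit section $e$.

Apply Lemma \ref{compare} to $\Pi$ and the frame $e,\bar e$. The two means are $\mu$ and $-\mu$. The map $v\mapsto e(-v)$ is another unit section of $\ell$, and its mean is $-\mu$, because $v\mapsto -v$ reverses the flow. Thus $\mu=0$. Now \eqref{compzero} and \eqref{band} give \eqref{wrong}. This is impossible, since $4\mid n$.

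\smallskip
\emph{Step 4: the case $H^2(\tilde M;\Z)\neq0$.} By Theorem \ref{BS}, $\tilde M$ has the cohomology ring of $\CP^m$. As $m$ is even, every deck transformation has Lefschetz number $m+1$ or $1$, so $M=\tilde M$.

We use the index count of Bott and Samelson. Let $\nu$ be as in (F2) for $t=\pi$. Since $\Phi_\pi=\id$, the time $\pi$ is conjugate with multiplicity $n-1$ on every geodesic. Fix two points that are not conjugate along any geodesic. A geodesic joining them has index at most $\nu-(n-1)$ if its length is less than $\pi$, and at least $\nu$ otherwise. By Morse theory, the Betti numbers of the loop space of $M$ vanish in the $2m-2$ degrees
\[
\nu-n+2,\ \dots,\ \nu-1.
\]
The minimal model of $M$ has two generators, of degrees $2$ and $2m+1$. So the loop space has rational Poincar\'e series $(1+s)/(1-s^{2m})$, and its Betti numbers are nonzero in all degrees congruent to $0$ or $1$ modulo $2m$. It follows that $2m\mid\nu$, and hence $4\mid\nu$. By (F2), $e^{i\pi B_0}-I$ is compact. This contradicts \eqref{halfperiod}, because $m$ is even.
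\end{proof}

\begin{theorem}\label{zerotrace}
The limit $\epsilon=\lim_{t\to0^+}(\theta_M(t)-\theta_X(t))$ exists and is finite. If $r=1$, then $\epsilon\in\Z$. If $r=2$ and $M$ is simply connected, then $\epsilon\in\frac12\Z$.
\end{theorem}

\begin{proof}
Since $c=0$, the difference $\Tr(P\Pi e^{-t\Delta_1})-\theta_M(t)$ converges to an integer. Put $\Pi'=\Pi-P\Pi$. By \eqref{band},
\[
\Tr(\Pi'e^{-t\Delta_1})=r\,\theta_X(t)-\theta_M(t)+(\text{an integer})+o(1).
\]
If $r=1$, then $\Pi'$ has finite rank, and the claim follows. If $r=2$, then Corollary \ref{rankone} applies to $\Pi'$, so the left side is $\theta_M(t)+O(1)$. The error converges to an integer when $N=1$. In all cases $\theta_M-\theta_X$ is bounded. It has an asymptotic expansion in powers of $t$, so it converges.
\end{proof}

\section{Rigidity for the spectrum on 1-forms}\label{rigid}

In this section $X$ is a model space of any dimension $n\geq 2$, and $M$ has the same spectrum on 1-forms. For a Riemannian invariant $I$ we write $\delta I=I(M)-I(X)$. For $n\ge4$, Theorem \ref{zerotrace} gives
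\begin{equation}\label{agree}
\delta a_{2j}(\Delta_0)=0\quad(2j<n),\qquad \delta a_n(\Delta_0)=(4\pi)^{n/2}\epsilon\quad(n\text{ even}).
\end{equation}

\subsection{The Ricci curvature}

\begin{proposition}\label{einstein}
The manifold $M$ is Einstein, with the same constant scalar curvature as $X$, and $\delta\int|\Rm|^2=0$.
\end{proposition}

\begin{proof}
We have $\delta V=0$. Also $\delta\bar R=0$, by \eqref{patodi} if $n\ne6$ and by \eqref{agree} if $n=6$. Put
\[
E=\int_M\Big|\ric-\frac Rng\Big|^2,\qquad S=\int_M(R-\bar R)^2.
\]
Both quantities vanish on $X$, and we must show that they vanish on $M$.

For $n=2$ we have $0=30\,\delta a_4(\Delta_1)=S$. For $n=3$ we have $0=360\,\delta a_4(\Delta_1)=78E+5S$. In both cases $M$ has constant curvature $1$.

For $n\ge5$, \eqref{subtract} and \eqref{agree} give
\[
10E+\Big(1+\frac{10}n\Big)S=0.
\]
So $E=S=0$, and then $\delta\alpha=0$ gives $\delta\int|\Rm|^2=0$.

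Let $n=4$, and put $w=\delta\int|{\rm W}|^2$. The equality $\delta a_4(\Delta_1)=0$ and the Chern--Gauss--Bonnet formula read
\[
-22w+128E-\tfrac23S=0,\qquad w-2E+\tfrac16S=32\pi^2\delta\chi.
\]
Therefore $84E+3S=704\pi^2\delta\chi$. By Theorem \ref{BS}, $\chi(M)\le3$. If $X=\CP^2$, then $\delta\chi\le0$, and so $E=S=w=0$. Otherwise $0\le\delta\chi\le2$ and $\epsilon\in\Z$. By \eqref{agree},
\[
5760\pi^2\epsilon=2w+2E+\tfrac{29}6S=64\pi^2\delta\chi+6E+\tfrac92S.
\]
The right side is nonnegative and at most $1120\pi^2\delta\chi\le2240\pi^2$. Hence $\epsilon=0$, and again $E=S=w=0$.
\end{proof}

\subsection{Local symmetry}

We next use $a_6$, following Sakai \cite{Sakai} and Donnelly \cite{Donnelly}.

\begin{proposition}\label{symmetric}
The manifold $M$ is locally symmetric.
\end{proposition}

\begin{proof}
If $X$ is a space form, Proposition \ref{einstein} shows that $M$ has constant curvature $1$. So let $X$ be one of the other model spaces. Put
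\[
D=\int|\nabla\Rm|^2,\qquad F=\int R_{ijkl}R_{klpq}R_{pqij}.
\]
By Proposition \ref{einstein}, Appendix \ref{app} and $\delta a_6(\Delta_1)=0$, we have
\begin{equation}\label{a6}
45360\,\delta a_6(\Delta_0)=\delta(-7D+24F),\qquad
-360n\,\delta a_6(\Delta_0)=\delta(D-3F).
\end{equation}
This linear system is nonsingular. If $\delta a_6(\Delta_0)=0$, it gives $D(M)=D(X)=0$, as required. For $n\ge8$ the equality $\delta a_6(\Delta_0)=0$ is part of \eqref{agree}.

For $X=\CP^2$, formula \eqref{euler} gives $\delta(D-3F)=0$, and so $\delta a_6(\Delta_0)=0$ by \eqref{a6}.

Let $X=\CP^3$. Then $\ric=8g$ and $V=\pi^3/6$. Bishop's inequality on $\tilde M$ gives $NV\le25\pi^3/96$, so $N=1$. Thus $\epsilon\in\frac12\Z$, and $\chi(M)\in\{2,4\}$ by Theorem \ref{BS}. From \eqref{euler}, \eqref{a6} and \eqref{agree} we obtain
\[
384\pi^3\delta\chi=-2\,\delta(D-3F)=4320\,(4\pi)^3\epsilon,
\]
that is, $\delta\chi=720\epsilon$. Since $|\delta\chi|\le2$, we get $\epsilon=0$, and so $\delta a_6(\Delta_0)=0$.
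\end{proof}

\begin{theorem}\label{main}
Let $M$ be a closed connected Riemannian manifold with the same spectrum on 1-forms as $X$.
\begin{enumerate}
\item[(i)] If $X$ is a closed manifold of constant positive curvature, then $M$ has the same constant curvature.
\item[(ii)] If $X$ is a compact symmetric space of rank one, then $M$ is isometric to $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
After scaling, $X$ is a model space. Part (i) follows from Proposition \ref{einstein}. Together with $\delta V=0$, it gives (ii) for $S^n$ and $\RP^n$.

Let $X$ be one of the remaining spaces. Then $\tilde M$ is a compact symmetric space all of whose geodesics are closed, so it has rank one. It is a simply connected model space, with parameter $d'$, whose curvature has been multiplied by some $\tau>0$.

On a rank one symmetric space, the Jacobi operator $R_v$ of a unit vector satisfies
\[
\tr R_v=\frac Rn,\qquad \tr R_v^2=\frac{|\ric|^2+\frac32|\Rm|^2}{n(n+2)}.
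\]
By Proposition \ref{einstein}, these numbers are the same for $M$ and $X$. With $s=n-1$, $e=d-1$ and $e'=d'-1$, this says
\[
\tau(s+3e')=s+3e,\qquad \tau^2(s+15e')=s+15e.
\]
Eliminating $\tau$ gives
\[
(e-e')\big(s^2-s(e+e')-15ee'\big)=0.
\]
Suppose that $e\ne e'$. If $e'=0$, then $n=d$, which is false. If $\{e,e'\}=\{1,3\}$, then $n=10$, which is not divisible by $4$. If one of $e,e'$ equals $7$, then $s=15$, and the other equals $1$. In this last case $\tau=2^{\pm1}$. The closed geodesics of $\tilde M$ then have length $\pi/\sqrt\tau$, which is incompatible with $\Phi_{2\pi N}=\id$.

Hence $e=e'$ and $\tau=1$, so $\tilde M$ is isometric to $X$. Since $\delta V=0$, the covering is trivial.
\end{proof}

\begin{remark}
For $2\le p\le n-2$, the projection onto exact $p$-forms has symbol rank $\binom{n-1}{p-1}>1$. It could therefore meet several bands, and the argument of Section \ref{recover} does not apply.
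\end{remark}

\section{K\"ahler manifolds and forms of arbitrary degree}\label{kahlersec}

For a K\"ahler metric, the missing relation between the terms of $a_4$ can be supplied by Chern numbers, as in \cite{CV,Li}. Those arguments need information about the cohomology of $M$. We obtain it from the periodicity of the geodesic flow.

The coefficient of $\bar RV$ in $a_2(\Delta_p)$ vanishes exactly when
\begin{equation}\label{pell}
6p(n-p)=n(n-1),\qquad\text{that is,}\qquad (n+1)^2-3(n-2p)^2=1.
\end{equation}
The even dimensions in which this happens are $n=6,96,1350,\dots$. It never happens for $p=0$.

\begin{theorem}\label{kahler}
Let $m\ge2$ and $0\le p\le 2m$. Let $M$ be a compact connected K\"ahler manifold with the same spectrum on $p$-forms as $\CP^m$. Then $M$ is holomorphically isometric to $\CP^m$, except possibly when all three of the following hold: $m\ge48$, the pair $(2m,p)$ satisfies \eqref{pell}, and the canonical bundle of $M$ is ample.

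In particular, $\CP^m$ is determined among K\"ahler manifolds by its spectrum on functions, for every $m\ge2$.
\end{theorem}

\begin{proof}
By Lemma \ref{model}(i), the operator $e^{2\pi i\sqrt{\Delta_p}}-I$ is compact. So $\Phi_{2\pi}=\id$ by (F3). By Theorem \ref{BS}, $\tilde M$ is a compact K\"ahler manifold with the integral cohomology ring of $\CP^m$. Its real cohomology is spanned by powers of the K\"ahler class, so its holomorphic Euler characteristic is $1$. This number is multiplicative under coverings, so $M=\tilde M$.

Let $x$ be the positive generator of $H^2(M;\Z)$. It is the class of an ample line bundle. Since $V=\pi^m/m!$, the K\"ahler class is $[\omega]=\pi x$. Write $c_1(M)=bx$. The Chern--Weil formulas \cite[Chapter 2]{BesseE} give $\bar R=4mb$. They also show that
\[
I_1=\int\big(R^2-2|\ric|^2\big),\qquad I_2=\int\big(|\Rm|^2-4|\ric|^2+R^2\big)
\]
are universal multiples of $c_1^2[\omega]^{m-2}$ and $c_2[\omega]^{m-2}$. In particular $I_1=(1-\frac1m)\bar R^2V$.

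\smallskip
\emph{The case $b\ge m+1$.} This case occurs whenever \eqref{pell} fails, because $a_2(\Delta_p)$ then gives $b=m+1$. By the theorem of Kobayashi and Ochiai \cite{KO}, a compact complex $m$-fold whose first Chern class is at least $m+1$ times an ample class is biholomorphic to $\CP^m$. So $\bar R$, $I_1$ and $I_2$ have their Fubini--Study values. In \eqref{patodi} we have
\[
\alpha=\frac1{60}\int R^2-\frac{I_1}{120}+\frac{I_2}{180},\qquad
\beta=-\frac{I_1+I_2}{12},\qquad \gamma=\frac{I_2}2.
\]
Thus $a_4(\Delta_p)$ shows that $\int R^2$ has its Fubini--Study value as well. It follows that $R=4m(m+1)$ everywhere, and that $\int|\Rm|^2$ has its Fubini--Study value. Every K\"ahler metric satisfies
\begin{equation}\label{hsc}
|\Rm|^2\ge\frac{2R^2}{m(m+1)},
\end{equation}
with equality exactly when the holomorphic sectional curvature is constant. So $M$ has holomorphic sectional curvature $4$, and it is holomorphically isometric to $\CP^m$.

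\smallskip
\emph{The solutions of \eqref{pell}.} If $m=3$, then $p=1$ or $5$. The Hodge star and Theorem \ref{main} show that $M$ is isometric to $\CP^3$. The two parallel complex structures of $\CP^3$ are exchanged by an isometry, so the isometry can be taken to be holomorphic.

Now let $n=2m\ge96$, and put $\eta=\frac{2n}{(n-2)(n-3)}$. Then \eqref{patodi} and \eqref{pell} give
\[
\binom np^{-1}a_4(\Delta_p)=\int\big(\lambda_1|\Rm|^2+\lambda_2|\ric|^2+\lambda_3R^2\big),
\]
where
\[
\lambda_1=\frac1{180}-\frac\eta{72},\qquad \lambda_2=\frac1{45}+\frac\eta{18},\qquad \lambda_3=-\frac\eta{72}.
\]
We have $\lambda_1>0$ and $\frac12\lambda_2+\lambda_3>0$. With $S=\int(R-\bar R)^2$, the value of $I_1$ gives $\int|\ric|^2=\bar R^2V/n+S/2$. Using \eqref{hsc}, we obtain
\[
\binom np^{-1}a_4(\Delta_p)\ge\kappa\bar R^2V,\qquad
\kappa=\frac{8\lambda_1}{n(n+2)}+\frac{\lambda_2}n+\lambda_3,
\]
and equality holds for the Fubini--Study metric. Since $\eta(n-4)>2$,
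\[
\kappa<\frac1{180n}\Big(\frac8{n+2}+4-5\Big)<0.
\]
Hence $b^2\ge(m+1)^2$. Either $b\ge m+1$, which was treated above, or $b<0$ and the canonical bundle is ample.
\end{proof}

\begin{remark}
The proof shows that an exception in Theorem \ref{kahler} would be a simply connected projective manifold of general type with the integral cohomology ring of $\CP^m$. We know of no such manifold, but we have not excluded one.
\end{remark}

\appendix
\section{Computations}\label{app}

Let $\ric=\lambda g$, with the sign convention that $R_{1212}=1$ on the unit sphere. We write $\doteq$ for equality up to terms that depend only on $n$, $\lambda$, $V$ and $\int|\Rm|^2$. Let $D$ and $F$ be as in Proposition \ref{symmetric}, and put $F'=\int R_{ikjl}R_{kplq}R_{piqj}$. The Lichnerowicz identity for the curvature tensor is
\[
D=F+4F'-2\lambda\int|\Rm|^2,
\]
so $4F'\doteq D-F$.

On functions, the formula for $a_6$ \cite{Sakai,Gilkey6} gives
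\[
7!\,a_6(\Delta_0)\doteq-3D+\frac{44}9F+\frac{80}9F'\doteq\frac19(-7D+24F).
\]
On 1-forms we have $\Delta_1=\nabla^*\nabla+\lambda$, and the curvature $\Omega$ of the cotangent bundle is divergence free. Gilkey's formula \cite{Gilkey6} therefore gives
\begin{align*}
&360\big(a_6(\Delta_1)-n\,a_6(\Delta_0)\big)\\
&\qquad\doteq\int\tr\big(8\Omega_{ij;k}\Omega_{ij;k}+12\Omega_{ij;kk}\Omega_{ij}-12\Omega_{ij}\Omega_{jk}\Omega_{ki}+6R_{ijkl}\Omega_{ij}\Omega_{kl}\big)\\
&\qquad=4D-12F'-6F\doteq D-3F.
\end{align*}
These two relations are \eqref{a6}.

Finally, let $\mathcal L$ be the cubic Chern--Gauss--Bonnet integrand, normalized so that the coefficient of $R^3$ is $1$. Its terms that do not involve the Ricci tensor integrate to $4F-8F'$. The integrand vanishes identically for $n\le5$, and $\int\mathcal L=384\pi^3\chi$ for $n=6$. Hence
\begin{equation}\label{euler}
-2(D-3F)\doteq
\begin{cases}
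0,& n=4,\\
384\pi^3\chi,& n=6.
\end{cases}
\end{equation}

\end{document}
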